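\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks

\def\rn{{\mathbb R^n}}
\def\cc{{\mathbb C}}
\def\ee{{\mathbb E}}
\def\pp{{\mathbb P}}
\def\cx{{\mathcal X}}
\def\ch{{\mathcal H}}
\def\ck{{\mathcal K}}
\def\cd{{\mathcal D}}
\def\cf{{\mathcal F}}
\def\cb{{\mathcal B}}
\def\ce{{\mathcal E}}
\def\ls{\lesssim}
\def\gs{\gtrsim}
\def\la{\langle}
\def\ra{\rangle}
\def\dz{\delta}
\def\tz{\theta}
\def\ez{\epsilon}
\def\oz{\omega}
\def\fz{\infty}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\bf Automatic $H_\infty$-Calculus and Predual Spaces of Banach
Completions of Orlicz-Hardy Spaces Associated with Operators
\footnotetext{{\it Mathematics Subject Classification}. Primary 42B35, 47A60;
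Secondary 42B25, 42B30.
\endgraf{\it Key words and phrases.} heat kernel bound, $H_\infty$-calculus,
quadratic estimate, Orlicz-Hardy space, VMO, predual space, Bellman function.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
{\bf Abstract.} Let $L$ generate a bounded analytic semigroup in $L^2(\rn)$
whose kernels have an upper bound of Poisson type. Jiang and Yang proved that
the dual of $\mathrm{VMO}_{\rho,L^\ast}(\rn)$ is the Banach completion
$B_{\oz,L}(\rn)$ of the Orlicz-Hardy space, under the further assumption that
$L$ is one-to-one, has dense range and has a bounded $H_\fz$-calculus. We
remove this assumption by proving that it follows from the kernel bound. More
generally, on any doubling metric measure space, a sectorial operator has a
bounded $H_\fz$-calculus in $L^2$ once its resolvents, and those of its adjoint,
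satisfy $L^2$-$L^q$ off-diagonal estimates for some $q>2$ and are uniformly
locally compact. No self-adjointness, accretivity, kernel regularity or
conservation property is needed. For Hilbert space valued functions, the
compactness cannot be omitted.
\end{minipage}
\end{center}

\section{Introduction}\label{s1}

Coifman and Weiss \cite{cw} realized $H^1(\rn)$ as the dual of a space of
functions of vanishing mean oscillation, and Janson \cite{ja} did the same for
the Banach completion of $H^p(\rn)$, $p<1$. The theory of such spaces associated
with an operator $L$, which began with \cite{adm,dy}, rests on two assumptions:
\begin{itemize}
\item[(a)] $L$ is sectorial of angle less than $\pi/2$ in $L^2(\rn)$, and the
kernels of $e^{-tL}$ have an upper bound of Poisson type;
\item[(b)] $L$ is one-to-one, has dense range and has a bounded
$H_\fz$-calculus in $L^2(\rn)$.
\end{itemize}
Under (a) and (b), Deng, Duong, Song, Tan and Yan \cite{ddsty} found a predual
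of $H^1_L(\rn)$. Jiang and Yang \cite[Theorem 4.4]{jy} extended this to Orlicz
functions $\oz$, in the form
\begin{equation}\label{1.1}
(\mathrm{VMO}_{\rho,L^\ast}(\rn))^\ast=B_{\oz,L}(\rn),\qquad
\rho(t)\equiv t^{-1}/\oz^{-1}(t^{-1}).
\end{equation}
Divergence form operators were treated in \cite{jy2}. The most general version
of \eqref{1.1} known to us is due to Liang, Yang and Yuan \cite{lyy}, who allow
doubling spaces and Davies-Gaffney estimates, and who again assume the bounded
$H_\fz$-calculus.

This assumption also appears, as a separate hypothesis, in the $L^p$ theory of
Duong and Robinson \cite{dr} and Duong and McIntosh \cite{dm}, and in later work
on Hardy spaces such as \cite{yz}. It holds for maximal accretive operators, but
not for all sectorial operators in a Hilbert space \cite{my}. Even for an
operator as simple as $b\Delta$, with $b$ a bounded accretive function, it was
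obtained by arguments of $T(b)$ type; see \cite{mn,akm}.

The purpose of this paper is to prove that {\it (a) implies (b)}, so that
{\it \eqref{1.1} holds without (b)}; see Theorem \ref{t4.1} below. We have not
found this implication in the literature. It is a special case of Theorem
\ref{t3.1}, which says the following. {\it Let $L$ be a sectorial operator in
$L^2$ of a doubling metric measure space. If the resolvents of $L$ and $L^\ast$
satisfy $L^2$-$L^q$ off-diagonal estimates for some $q>2$ and are uniformly
locally compact, then}
\begin{equation}\label{1.2}
\int_0^\fz\|tL(I+tL)^{-2}f\|_{L^2}^2\,\frac{dt}t\le C\|f\|_{L^2}^2,
\end{equation}
{\it and $L$ has a bounded $H_\fz$-calculus on the closure of its range.} Thus,
for operators of this kind, the calculus can be deleted from the hypotheses of
\cite{lyy} as well (Theorem \ref{t4.2}), and the $L^2$ calculus assumed in
\cite{dr,dm} is automatic. The conditions on $\oz$ are those of \cite{jy} and
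\cite{lyy}, respectively.

Here is an outline of the proof of \eqref{1.2}. For $b>0$, a least squares
problem approximates $f$, near a point and at a given scale, by $u+\phi$, where
$Lu$ and $L^\ast\phi$ are small. Its minimum is a supermartingale along a Markov
chain of points and scales, and this yields square function estimates for the
minimizers. The decomposition of $f$ needed for \eqref{1.2} corresponds to the
inadmissible value $b=-1$. Local compactness forces the functions $\phi$ for
$b=1,\dots,D$ to be linearly dependent up to square summable errors, if $D$ is
large. This dependence allows us to extrapolate to $b=-1$.

The use of a Bellman function with a parameter, followed by extrapolation of a
rational function of that parameter, comes from the matrix Carleson embedding
theorems of Nazarov, Pisier, Treil and Volberg \cite{nptv} and, most directly,
Culiuc and Treil \cite{ct}. There the dimension is finite from the start. Our
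substitute, Lemma \ref{l3.3}, is modeled on the dimension estimates for harmonic
functions of Colding and Minicozzi \cite{cm} and Li \cite{li}.

The paper is organized as follows. Section \ref{s2} contains the assumptions on
$L$, some weighted estimates and the definitions of the function spaces. In
Section \ref{s3}, we prove \eqref{1.2}. In Section \ref{s4}, we deduce the
predual theorems and give examples.

We write $A\ls B$ if $A\le CB$ for a constant $C$ independent of the functions,
points and scales involved, and $A\sim B$ if $A\ls B\ls A$. The symbol $\chi_E$
denotes the characteristic function of $E$, and $\fint_E$ the average over $E$.

\section{Preliminaries}\label{s2}

\subsection{Two assumptions on the resolvents}\label{s2.1}

Let $(\cx,d)$ be a metric space with a Borel measure $\mu$. Put
$V(x,r)\equiv\mu(B(x,r))$ and assume that, for some $n>0$,
$$0<V(x,\lambda r)\le C\lambda^nV(x,r)<\fz\qquad(x\in\cx,\ r>0,\ \lambda\ge1).$$
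Fix $m>0$ and $0<\tz\le\min\{1,m\}$, and set
$$w_t(x,y)\equiv\frac1{V(x,t+d(x,y))}\Big(\frac t{t+d(x,y)}\Big)^\tz,\qquad
d_t(x,y)\equiv\min\Big\{1,\frac{d(x,y)}t\Big\}.$$

\begin{lem}\label{l2.1}
Let $0<s\le t$ and $0\le\gamma<\tz$.

{\rm(i)} $w_t(x,y)\sim w_t(y,x)$, and $w_t(x,y)\sim w_t(x',y)$ if
$d(x,x')\le4t$. Moreover, $\int w_t(x,y)\,d\mu(y)\sim1$ and
$\int_{d(x,y)\ge Rt}w_t(x,y)\,d\mu(y)\ls R^{-\tz}$ for $R\ge1$.

{\rm(ii)} $(s/t)^\tz w_t\le w_s\ls(t/s)^nw_t$, and
$w_s(x,y)\ls(s/t)^\tz w_t(x,y)$ if $d(x,y)\ge t$.

{\rm(iii)} $\int w_s(y,z)d_t(y,z)^\gamma[w_t(x,y)+w_t(x,z)]\,d\mu(z)
\ls(s/t)^\gamma w_t(x,y)$.
\end{lem}

\begin{proof}
Parts (i) and (ii) follow from doubling and summation over dyadic annuli, as
does $\int w_s(y,z)d_t(y,z)^\gamma\,d\mu(z)\ls(s/t)^\gamma$. Put
$r\equiv t+d(x,y)$. If $d(y,z)\le r/2$, then $w_t(x,z)\ls w_t(x,y)$. Otherwise,
$w_s(y,z)\ls(s/r)^\tz/V(y,r)\ls(s/t)^\tz w_t(x,y)$. Together with (i), these
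estimates give (iii).
\end{proof}

Let $\Omega\subset\cx$ be measurable, $\ck$ a separable complex Hilbert space and
$L^2\equiv L^2(\Omega;\ck)$. Functions on $\Omega$ are extended by zero. Let $L$
be a {\it sectorial} operator of angle $\nu<\pi$ in $L^2$. That is, $L$ is closed
and densely defined, its spectrum lies in
$S_\nu\equiv\{z:|\arg z|\le\nu\}\cup\{0\}$, and $\lambda(L-\lambda I)^{-1}$ is
bounded outside every larger sector. Write
$$J_t\equiv(I+t^mL)^{-1},\qquad J_t'\equiv(I+t^mL^\ast)^{-1}.$$

\medskip\noindent{\bf Assumption (L1).} There are $q\in(2,\fz)$ and $C>0$ such
that, for all $t>0$, $y,z\in\cx$, $T\in\{J_t,J'_t\}$ and $g\in L^2$ supported in
$B(z,t)$,
$$\Big(\fint_{B(y,t)}|Tg|^q\,d\mu\Big)^{1/q}\le Cw_t(y,z)V(z,t)^{1/2}\|g\|_{L^2}.$$

\noindent{\bf Assumption (L2).} For every $\ez>0$ there is an $N$ such that, for
all $t>0$ and all balls $B,B'$ of radius $t$, the operator $\chi_BJ_t\chi_{B'}$
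is within $\ez$, in operator norm, of an operator of rank at most $N$.

\medskip

Both assumptions are unchanged when $L$ is replaced by $L^\ast$.

\begin{lem}\label{l2.2}
Suppose that $-L$ generates a strongly continuous semigroup whose kernels satisfy
\begin{equation}\label{2.1}
\|p_{t^m}(y,z)\|_{\ck\to\ck}\le Cw_t(y,z)\qquad(t>0).
\end{equation}
Then {\rm(L1)} holds. If $\dim\ck<\fz$, then {\rm(L2)} holds. If $\mu(\cx)=\fz$,
then $L$ is one-to-one and has dense range.
\end{lem}

\begin{proof}
By Schur's test the semigroup is bounded, and
$J_t=\int_0^\fz e^{-s}e^{-st^mL}\,ds$. Also,
\begin{equation}\label{2.2}
|e^{-r^mL}g(y)|^2\ls\int w_r(y,z)|g(z)|^2\,d\mu(z)\le V(y,r)^{-1}\|g\|_{L^2}^2.
\end{equation}
Let $g$ be a unit vector supported in $B(z,t)$. If $s\ge1$ or $d(y,z)\ge3t$,
Lemma \ref{l2.1} gives $|e^{-st^mL}g|\ls(1+s)^{\tz/m}w_t(y,z)V(z,t)^{1/2}$ on
$B(y,t)$. Otherwise, \eqref{2.2} and the $L^2$ bound give
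$$\Big(\fint_{B(y,t)}|e^{-st^mL}g|^q\,d\mu\Big)^{1/q}
\ls s^{-\frac nm(\frac12-\frac1q)}V(y,t)^{-1/2},$$
and here $V(y,t)^{-1/2}\sim w_t(y,z)V(z,t)^{1/2}$. Take $q>2$ with
$\frac nm(\frac12-\frac1q)<1$ and integrate in $s$. The same applies to $L^\ast$,
so (L1) holds.

The part $s<\ez$ of the integral for $J_t$ has norm $\ls\ez$. The rest has a
kernel bounded by $C_\ez w_t$. If $\dim\ck<\fz$, the restriction of this kernel
to $B\times B'$ has Hilbert-Schmidt norm bounded in terms of $\ez$ alone, and
(L2) follows. Finally, if $\mu(\cx)=\fz$ and $Lg=0$, then letting $r\to\fz$ in
\eqref{2.2} gives $g=0$. Likewise $L^\ast$ is one-to-one, so $L$ has dense range.
\end{proof}

\subsection{Weighted estimates}\label{s2.2}

Assume (L1). For $s>0$, choose a maximal $s$-separated set $\{z_j\}$ and a Borel
partition $\{E_j\}$ of $\cx$ with $B(z_j,s/2)\subset E_j\subset B(z_j,s)$. Put
$\bar g\equiv\sum_j\chi_{E_j}(\fint_{E_j}|g|^2\,d\mu)^{1/2}$. Summing (L1) over
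the functions $g\chi_{E_j}$, we obtain, for $T\in\{J_s,J_s'\}$,
\begin{equation}\label{2.3}
\Big(\fint_{B(y,s)}|Tg|^q\,d\mu\Big)^{1/q}\ls\int w_s(y,z)\bar g(z)\,d\mu(z)
\ls\Big(\int w_s(y,z)|g(z)|^2\,d\mu(z)\Big)^{1/2}.
\end{equation}
If $s\le t$, squaring, integrating against $w_t(x,y)\,d\mu(y)$ and using Lemma
\ref{l2.1} gives
\begin{equation}\label{2.4}
\int|Tg|^2w_t(x,\cdot)\,d\mu\ls\int|g|^2w_t(x,\cdot)\,d\mu.
\end{equation}

Let $\ch$ be the space of all measurable $g:\Omega\to\ck$ for which the right side
of \eqref{2.4} is finite. It does not depend on $x$ or $t$, and $L^2$ is
continuously and densely embedded in it. By \eqref{2.4}, $J_s$ and $J_s'$ extend
to $\ch$, with \eqref{2.3} and \eqref{2.4} still valid. The extensions satisfy
the resolvent identity and tend strongly to $I$ as $s\to0$. Hence
$J_s=(I+s^mL)^{-1}$ and $J_s'=(I+s^mL')^{-1}$ for closed operators in $\ch$, which
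we denote by $L$ and $L'$. Let $\cd$ and $\cd'$ be their domains.

Set $\eta\equiv\tz/4$. For a weight $W$, write
$\la g,g'\ra_W\equiv\int\la g,g'\ra_\ck W\,d\mu$.

\begin{lem}\label{l2.3}
Suppose that $W\sim w_t(x,\cdot)$ and
\begin{equation}\label{2.5}
|W(y)-W(z)|\ls d_t(y,z)^\eta[W(y)+W(z)]\qquad(y,z\in\cx).
\end{equation}
Let $\dagger$ denote the adjoint for $\la\cdot,\cdot\ra_W$. Then, in the
corresponding operator norm, $\|J_s^\dagger-J_s'\|\ls(s/t)^\eta$ for $0<s\le t$.
\end{lem}

\begin{proof}
For $g,g'\in L^2$ with bounded supports,
$$\la J'_sg,g'\ra_W-\la g,J_sg'\ra_W=\la g,[J_s,W]g'\ra_{L^2}.$$
Put $\Lambda(y,z)\equiv[(s/t)^\eta+d_t(y,z)^\eta][W(y)+W(z)]$. If $y\in E_i$ and
$z\in E_j$, the oscillation of $W$ on $E_i\cup E_j$ is $\ls\Lambda(y,z)$.
Subtracting the constant $W(z_j)$ from $W$ and using (L1), we get
$$\|\chi_{E_i}[J_s,W]\chi_{E_j}\|_{L^2\to L^2}
\ls w_s(y,z)\Lambda(y,z)[\mu(E_i)\mu(E_j)]^{1/2}.$$
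Therefore
$$|\la g,[J_s,W]g'\ra_{L^2}|\ls\iint w_s(y,z)\Lambda(y,z)\bar g(y)\bar g'(z)
\,d\mu(y)\,d\mu(z).$$
By Lemma \ref{l2.1}(iii), $\int w_s(y,z)\Lambda(y,z)\,d\mu(z)\ls(s/t)^\eta W(y)$,
and the same holds with $y$ and $z$ interchanged. The Cauchy-Schwarz inequality
finishes the proof.
\end{proof}

\subsection{The spaces $\mathrm{VMO}_{\rho,L}(\rn)$ and $B_{\oz,L}(\rn)$}\label{s2.3}

We recall the setting of \cite{jy}, which is needed only in Section \ref{s4}.
Assumption (a) means that $L$ is sectorial of angle less than $\pi/2$ in
$L^2(\rn)$ and
\begin{equation}\label{2.6}
|p_t(x,y)|\le t^{-n/m}g(|x-y|/t^{1/m}),
\end{equation}
where $g$ is positive, bounded and decreasing, and $r^{n+\ez}g(r)\to0$ as
$r\to\fz$ for some $\ez>0$. The supremum of these $\ez$ is denoted by $\tz(L)$.

\medskip\noindent{\bf Assumption (c).} The function $\oz:(0,\fz)\to(0,\fz)$ is
continuous, strictly increasing and subadditive, and $\oz(st)\ls t\oz(s)$ for
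$t\ge1$. Its critical lower type $\widetilde p_0(\oz)$, the supremum of all $p$
such that $\oz(st)\ls t^p\oz(s)$ for $t\le1$, lies in $(n/(n+\tz(L)),1]$.

\medskip

Let $\rho$ be as in \eqref{1.1} and fix an integer
$s\ge\lfloor\frac nm(1/\widetilde p_0(\oz)-1)\rfloor$. Consider functions $f$ with
$\int|f|^2(1+|x|)^{-n-\ez}\,dx<\fz$, where $\ez=\tz(L)$, or $\ez$ is any finite
number if $\tz(L)=\fz$. The norm of $\mathrm{BMO}_{\rho,L}(\rn)$ is the supremum,
over all balls $B$ with radius $r_B$, of
$$\frac1{\rho(|B|)}\Big(\fint_B|(I-e^{-r_B^mL})^{s+1}f|^2\,dx\Big)^{1/2}.$$
The subspace $\mathrm{VMO}_{\rho,L}(\rn)$ consists of those $f$ for which this
quantity tends to zero, uniformly in $B$, in each of the three limits $r_B\to0$,
$r_B\to\fz$ and $\mathrm{dist}(0,B)\to\fz$.

A {\it molecule} is, up to a fixed normalizing constant, a function
$$\int_0^\fz(t^mL)^{s+1}e^{-t^mL}(I-e^{-t^mL})^{s+1}a(\cdot,t)\,\frac{dt}t,$$
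where $a$ is supported in the tent over a ball $B$ and
$\iint|a|^2\frac{dx\,dt}t\le|B|^{-1}\rho(|B|)^{-2}$. The Banach completion
$B_{\oz,L}(\rn)$ of the Orlicz-Hardy space $H_{\oz,L}(\rn)$ consists of the sums
$\sum_j\lambda_j\alpha_j$ in $(\mathrm{BMO}_{\rho,L^\ast}(\rn))^\ast$, with
molecules $\alpha_j$ and $\{\lambda_j\}\in\ell^1$. Its norm is the infimum of
$\sum_j|\lambda_j|$ over all such representations.

\section{Quadratic estimates}\label{s3}

In this section, we assume (L1) and (L2) and prove \eqref{1.2}. Let $t_0>0$,
$K\in\mathbb N$, $\dz\in(0,1/2]$ and $t_k\equiv\dz^kt_0$. No constant will depend
on $t_0$ or $K$. In Subsections \ref{s3.1} and \ref{s3.2}, implicit constants are
also independent of $\dz$.

\subsection{A martingale of weights}\label{s3.1}

\begin{lem}\label{l3.1}
If $\dz$ is small enough, there are Borel functions $W_k$, $0\le k\le K$, and
$\nu_k$, $0\le k<K$, on $\cx\times\cx$, which are probability densities in the
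second variable, such that $W_k\sim w_{t_k}$, $\nu_k\sim w_{t_k}$, each
$W_k(x,\cdot)$ satisfies \eqref{2.5} with $t=t_k$, and
\begin{equation}\label{3.1}
W_k(x,y)=\int\nu_k(x,x')W_{k+1}(x',y)\,d\mu(x').
\end{equation}
\end{lem}

\begin{proof}
Normalize the function
$$\sum_{j\ge0}2^{-j\tz}V(x,2^jt_k)^{-1}\Big(2-\frac{d(x,y)}{2^jt_k}\Big)_+$$
to a probability density $\pi_k(y,x)$ in $x$. Then $\pi_k\sim w_{t_k}$ and
\begin{equation}\label{3.2}
|\pi_k(y,x)-\pi_k(y',x)|\ls t_k^{-1}d(y,y')\,w_{t_k}(y,x)
\qquad\mbox{if }d(y,y')\le t_k.
\end{equation}
Fix $k$ and $x$, and write $t\equiv t_k$ and $w\equiv w_t(x,\cdot)$. Define
$g_k\equiv\pi_k(\cdot,x)$ and
$g_l(y)\equiv\int\pi_l(y,z)g_{l-1}(z)\,d\mu(z)$ for $k<l\le K$. Let $[g]$ be the
best constant in
$$|g(y)-g(y')|\le[g]\,d_t(y,y')^{2\eta}\,[w(y)+w(y')].$$
Then $[g_k]\ls1$, and Lemma \ref{l2.1}(iii) gives
\begin{equation}\label{3.3}
|g_l-g_{l-1}|\ls[g_{l-1}](t_l/t)^{2\eta}w.
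\end{equation}
We claim that $[g_l]\le A[g_{l-1}]$ with $A$ independent of $\dz$. For
$d(y,y')\ge t_l$, the required bound follows from \eqref{3.3}. For
$d(y,y')<t_l$, it follows from \eqref{3.2}, Lemma \ref{l2.1}(iii) and the identity
$$g_l(y)-g_l(y')=\int[\pi_l(y,z)-\pi_l(y',z)][g_{l-1}(z)-g_{l-1}(y)]\,d\mu(z).$$
If $\dz^\eta\le\min\{1/A,1/2\}$, we conclude that, for $k\le l\le K$,
$$[g_l]\ls\dz^{-\eta(l-k)},\qquad|g_K-g_l|\ls\dz^{\eta(l+1-k)}w.$$
Taking $l=k$ shows that $g_K\sim w$ for small $\dz$. If $0<d(y,y')\le t$, take the
largest $l\le K$ with $d(y,y')\le t_l$. Then either $l=K$ or
$\dz^{l+1-k}<d(y,y')/t$, so the two bounds give
$|g_K(y)-g_K(y')|\ls d_t(y,y')^\eta w(y)$.

Now put $Z_k(x)\equiv\int g_K\,d\mu\sim1$, $W_k(x,\cdot)\equiv g_K/Z_k(x)$ and
$$\nu_k(x,x')\equiv\pi_k(x',x)Z_{k+1}(x')/Z_k(x).$$
Fubini's theorem gives \eqref{3.1}. Integrating \eqref{3.1} in $y$ shows that
$\nu_k(x,\cdot)$ is a probability density.
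\end{proof}

Fix $x_0\in\cx$. Let $X_0=x_0,X_1,\dots,X_K$ be the Markov chain with transition
densities $\nu_k$, followed by a last step $Y$ with density $W_K(X_K,\cdot)$. Let
$\cf_k\equiv\sigma(X_0,\dots,X_k)$ and $\ee_k\equiv\ee(\cdot\,|\cf_k)$. By
\eqref{3.1}, the conditional density of $Y$ given $\cf_k$ is $W_k(X_k,\cdot)$.
Denote by $\la\cdot,\cdot\ra_k$ and $\|\cdot\|_k$ the random inner product and
norm on $\ch$ with weight $W_k(X_k,\cdot)$. Then
$\la g,g'\ra_k=\ee_k\la g(Y),g'(Y)\ra_\ck$. Hence, for stopping times
$S\le T\le K$ and $\cf_S$-measurable $\ch$-valued $g,g'$,
\begin{equation}\label{3.4}
\ee_S\la g,g'\ra_T=\la g,g'\ra_S.
\end{equation}

By Lemma \ref{l2.3}, we can fix $\beta\in(0,1]$, independent of $\dz$, with the
following property. If
$$\tau_k\equiv(\beta t_k)^m,\qquad R_k\equiv(I+\tau_kL)^{-1},\qquad
R_k'\equiv(I+\tau_kL')^{-1},$$
then, with adjoints and norms taken for $\la\cdot,\cdot\ra_k$,
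\begin{equation}\label{3.5}
\|R_l^\dagger-R_l'\|\le\tfrac12\dz^{\eta(l-k)}\qquad(k\le l\le K).
\end{equation}
Put $Q_k\equiv R_k(I-R_k)=\tau_kL(I+\tau_kL)^{-2}$ and $P_k\equiv J'_{t_k}$. By
\eqref{2.4}, the operators $R_l$, $R_l'$ and $P_l$ with $l\ge k$ are uniformly
bounded for $\|\cdot\|_k$. In particular,
\begin{equation}\label{3.6}
\|(I-P_k)\phi\|_k\ls\|\tau_kL'\phi\|_k\qquad(\phi\in\cd').
\end{equation}

\subsection{Functions on which $L^\ast$ is small}\label{s3.2}

For a linear map $\Phi$ from a subspace of $\cc^D$ into $\ch$, let $\|\Phi\|_k$ be
its Hilbert-Schmidt norm with respect to $\|\cdot\|_k$. For $\Phi:\cc^D\to\ch$ and
$1\le i\le D$, set
$$a_{i,k}(\Phi)\equiv\min\{\|\Phi|_U\|_k:\ U\subset\cc^D,\ \dim U=i\}.$$
Thus $a_{i,k}(\Phi)^2$ is the sum of the squares of the $i$ smallest singular
values of $\Phi$. Clearly $|a_{i,k}(\Phi)-a_{i,k}(\Psi)|\le\|\Phi-\Psi\|_k$.

\begin{lem}\label{l3.2}
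There is a constant $C_1$, independent of $\dz$ and $D$, such that, for every
$\Phi:\cc^D\to\ch$,
$$\ee_k\max_{k\le l\le K}a_{i,l}(P_k\Phi)^2\le C_1a_{i,k}(\Phi)^2.$$
\end{lem}

\begin{proof}
Condition on $\cf_k$. By summing over an orthonormal basis of a minimizing
subspace, it suffices to prove
$\ee_k\max_{l\ge k}\|P_kg\|_l^2\le C_1\|g\|_k^2$ for $g\in\ch$. Put $t\equiv t_k$,
$F\equiv|P_kg|^2$, and
$$H(y)\equiv\int w_t(y,\cdot)|g|^2\,d\mu,\qquad
F^\ast(y)\equiv\max_{k\le l\le K}\int w_{t_l}(y,\cdot)F\,d\mu.$$
Let $M$ be the Hardy-Littlewood maximal operator. By Lemma \ref{l2.1} and
\eqref{2.4}, on $B(y,t)$ we have
$$F^\ast\ls M(F\chi_{B(y,2t)})+\int w_t(y,\cdot)F\,d\mu
\ls M(F\chi_{B(y,2t)})+H(y).$$
By \eqref{2.3} and a covering of $B(y,2t)$ by boundedly many balls of radius $t$,
we have $(\fint_{B(y,2t)}F^{q/2}\,d\mu)^{2/q}\ls H(y)$. Since $M$ is bounded on
$L^{q/2}$, it follows that $\fint_{B(y,t)}F^\ast\,d\mu\ls H(y)$. Integrating
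against $w_t(X_k,y)\,d\mu(y)$ and using Lemma \ref{l2.1}, we obtain
\begin{equation}\label{3.7}
\ee_kF^\ast(Y)\ls\|g\|_k^2.
\end{equation}

We now argue as in the proof of Ottaviani's inequality. Given $\lambda>0$, stop at
the first $l\ge k$ with $\|P_kg\|_l^2>\lambda$. Given $\cf_l$, the event
$d(Y,X_l)<t_l$ has probability $\gs1$, and on it $F^\ast(Y)>c\lambda$ for a
constant $c>0$. Therefore
$$\pp\Big(\max_{l\ge k}\|P_kg\|_l^2>\lambda\,\Big|\,\cf_k\Big)
\ls\pp(F^\ast(Y)>c\lambda\,|\,\cf_k).$$
Integrate in $\lambda$ and apply \eqref{3.7}.
\end{proof}

The next lemma is the only place where (L2) is used. Let
$$G_k\equiv\{d(X_k,X_{k+1})<t_{k+1}\}\qquad(0\le k<K).$$

\begin{lem}\label{l3.3}
There is a constant $C_2$, independent of $\dz$, and an integer $D$, depending on
$\dz$, with the following property. On $G_k$, every linear map
$\Phi:\cc^D\to\cd'$ with $a_{1,k}(\Phi)>\|\tau_kL'\Phi\|_k$ satisfies
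$$a_{i,k+1}(\Phi)^2\le C_2\dz^\tz a_{i,k}(\Phi)^2
\qquad\mbox{for some }i\in\{1,\dots,D\}.$$
\end{lem}

\begin{proof}
Write $x\equiv X_k$, $t\equiv t_k$ and $B\equiv B(x,t)$. Consider the operator
$Tg\equiv\mu(B)^{-1/2}\chi_BP_kg$ from $(\ch,\|\cdot\|_k)$ to $L^2$. Its norm is
$\ls1$. We claim that, for $\ez\in(0,1)$, it is within $\ez$ of an operator of
rank at most $N(\ez)$, where $N(\ez)$ depends only on $\ez$.

To see this, use the partition $\{E_j\}$ with $s=t$, and let $R\ge2$. By
\eqref{2.3}, Lemma \ref{l2.1}(i) and the Cauchy-Schwarz inequality, the cells with
$d(x,z_j)\ge Rt$ contribute an operator of norm $\ls R^{-\tz/2}$. There are $\ls R^n$
other cells, and on each of them
$\|g\chi_{E_j}\|_{L^2}\le C_R\,\mu(B)^{1/2}\|g\|_k$. Choosing $R$ large and then
applying (L2) to each $\chi_BP_k\chi_{E_j}$ proves the claim.

Let $s_1\ge\dots\ge s_D>0$ be the singular values of $\Phi$ for $\|\cdot\|_k$.
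Choose an orthonormal basis $\{c_l\}$ of $\cc^D$ such that the functions
$e_l\equiv\Phi c_l/s_l$ are orthonormal for $\la\cdot,\cdot\ra_k$. The hypothesis
gives $\sum_l\|\tau_kL'e_l\|_k^2\le1$, and the claim gives
$\sum_l\|Te_l\|_{L^2}^2\ls N(\ez)+\ez^2D$.

On $G_k$, we have $W_{k+1}(X_{k+1},\cdot)\sim w_{\dz t}(x,\cdot)$. By Lemma
\ref{l2.1}(ii), this weight is $\ls\dz^\tz w_t(x,\cdot)$ outside $B$ and
$\ls\dz^{-n}/\mu(B)$ on $B$. Write $e_l=P_ke_l+(I-P_k)e_l$ on $B$ and use
\eqref{3.6}. The numbers $\lambda_l\equiv\|e_l\|_{k+1}^2$ then satisfy
$$\sum_{l=1}^D\lambda_l\ls\dz^\tz D+\dz^{-n}[N(\ez)+\ez^2D+1].$$
Take $\ez^2=\dz^{n+\tz}$ and $D\ge\dz^{-n-\tz}[N(\ez)+1]$. Then
$\sum_l\lambda_l\le\kappa D$, where $\kappa\equiv C_2\dz^\tz$.

Let $j$ be the smallest index in $\{0,\dots,D\}$ that maximizes
$\sum_{l\le j}(\lambda_l-\kappa)$. Then $j<D$, and
$\sum_{j<l\le j'}(\lambda_l-\kappa)\le0$ for all $j'>j$. Since $s_l^2$ is
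nonincreasing, summation by parts gives
$$a_{D-j,k+1}(\Phi)^2\le\sum_{l>j}s_l^2\lambda_l\le\kappa\sum_{l>j}s_l^2
=\kappa\,a_{D-j,k}(\Phi)^2.\qedhere$$
\end{proof}

We now fix $\dz$ so small that Lemma \ref{l3.1} applies and
\begin{equation}\label{3.8}
4C_1C_2\dz^\tz\le1,
\end{equation}
and we fix the corresponding $D$. From here on, constants may depend on $\dz$ and
$D$.

\subsection{Bellman functions with a parameter}\label{s3.3}

Fix $f\in L^2$. For $b\in\{1,\dots,D\}$ and $(u,\phi)\in\cd\times\cd'$, set
$$F^b_k(u,\phi)\equiv\|f-u-\phi\|_k^2+\|u\|_k^2+\|\tau_kLu\|_k^2
+b^{-1}\big(\|\phi\|_k^2+\|\tau_kL'\phi\|_k^2\big).$$
This functional is coercive for the graph norms, so it has a unique minimizer
$(u_k^b,\phi_k^b)$. The minimizer is a Borel function of $X_k$, being a limit of
Galerkin approximations. Denote the minimum by $\cb_k^b$; then
$\cb_k^b\le\|f\|_k^2$. Put
$$r_k^b\equiv f-u_k^b-\phi_k^b,\qquad h_k^b\equiv r_k^b-b^{-1}\phi_k^b.$$
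The Euler-Lagrange equations are
\begin{align}
\la r_k^b-u_k^b,v\ra_k&=\la\tau_kLu_k^b,\tau_kLv\ra_k&&(v\in\cd),\label{3.9}\\
\la h_k^b,\psi\ra_k&=b^{-1}\la\tau_kL'\phi_k^b,\tau_kL'\psi\ra_k&&(\psi\in\cd').
\label{3.10}
\end{align}
We omit the index $b$ in the next two lemmas.

\begin{lem}\label{l3.4}
For all stopping times $S\le K$ and $S_1\le S_2\le\dots\le K$, each of the
following quantities is $\ls\|f\|_0^2$:

{\rm(i)} $\ee(\|u_S\|_S^2+\|\phi_S\|_S^2)$;

{\rm(ii)} $\sum_j\ee(\|u_{S_{j+1}}-u_{S_j}\|_{S_{j+1}}^2
+\|\phi_{S_{j+1}}-\phi_{S_j}\|_{S_{j+1}}^2)$;

{\rm(iii)} $\sum_{k=0}^K\ee(\|\tau_kLu_k\|_k^2+\|\tau_kL'\phi_k\|_k^2)$.
\end{lem}

\begin{proof}
By \eqref{3.4}, $\ee\cb_S\le\ee\|f\|_S^2=\|f\|_0^2$. This gives (i) and bounds the
term $k=K$ in (iii). Let $S\le T\le K$ be stopping times. Expanding the quadratic
functional $F_T$ at its minimizer, we find
$$\cb_T+\|u_S-u_T\|_T^2+b^{-1}\|\phi_S-\phi_T\|_T^2\le F_T(u_S,\phi_S).$$
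Since $\tau_T\le\tau_S$, \eqref{3.4} gives $\ee F_T(u_S,\phi_S)\le\ee\cb_S$. Hence
(ii) follows by telescoping. For $S=k$ and $T=k+1$, we have more precisely
$$\ee F_{k+1}(u_k,\phi_k)=\ee\cb_k-(1-\dz^{2m})\,
\ee\big(\|\tau_kLu_k\|_k^2+b^{-1}\|\tau_kL'\phi_k\|_k^2\big),$$
and telescoping gives (iii).
\end{proof}

\begin{lem}\label{l3.5}
$\sum_{k=0}^K\ee\|R_kh_k\|_k^2\ls\|f\|_0^2$.
\end{lem}

\begin{proof}
Condition on $\cf_k$, and take adjoints for $\la\cdot,\cdot\ra_k$. Let
$\|g\|_k=1$ and $\varphi\equiv R_k^\dagger g$. For $l\ge k$, we have
$R_k(I-R_l)=\dz^{m(l-k)}(I-R_k)R_l$. By \eqref{3.5} and $\eta\le m$,
$$\|(I-R_l')\varphi\|_k\le\|(R_l^\dagger-R'_l)\varphi\|_k
+\|[R_k(I-R_l)]^\dagger g\|_k\ls\dz^{\eta(l-k)}.$$
Put $\varphi_k\equiv R_k'\varphi$ and $\varphi_l\equiv(R_l'-R_{l-1}')\varphi$ for
$k<l\le K$. Since $\tau_lL'R_l'=I-R_l'$, it follows that
$$\varphi=\sum_{l=k}^K\varphi_l+(I-R_K')\varphi,\qquad
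\|\varphi_l\|_k+\|\tau_lL'\varphi_l\|_k\ls\dz^{\eta(l-k)}.$$
By \eqref{3.4} and \eqref{3.10},
$$\la h_k,\varphi_l\ra_k=\ee_k\big[\la h_k-h_l,\varphi_l\ra_l
+b^{-1}\la\tau_lL'\phi_l,\tau_lL'\varphi_l\ra_l\big].$$
Apply the Cauchy-Schwarz inequality and \eqref{3.4}, sum over $l$, and take the
supremum over $g$. We obtain
$$\|R_kh_k\|_k^2\ls\sum_{l=k}^K\dz^{\eta(l-k)}\,
\ee_k\big[\|h_k-h_l\|_l^2+\|\tau_lL'\phi_l\|_l^2\big]+\dz^{\eta(K-k)}\|h_k\|_k^2.$$
Now $h_k=f-u_k-(1+b^{-1})\phi_k$. So Lemma \ref{l3.4}(i) gives
$\ee\|h_k\|_k^2\ls\|f\|_0^2$. Lemma \ref{l3.4}(ii), applied to each residue class
modulo $j$, gives
$\sum_{k\le K-j}\ee\|h_k-h_{k+j}\|_{k+j}^2\ls j\|f\|_0^2$. Take expectations, sum
over $k$, and use Lemma \ref{l3.4}(iii).
\end{proof}

\subsection{Linear dependence of the minimizers}\label{s3.4}

Define $\Phi_k:\cc^D\to\cd'$ by $\Phi_kc\equiv\sum_{b=1}^Dc_b\phi_k^b$, and let
$$\sigma_k\equiv a_{1,k}(\Phi_k)=\min_{|c|=1}\|\Phi_kc\|_k.$$

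\begin{lem}\label{l3.6}
$\sum_{k=0}^{K-1}\ee\,\sigma_k^2\ls\|f\|_0^2$.
\end{lem}

\begin{proof}
Consider the events
$$\ce_{i,k}\equiv G_k\cap\{a_{i,k+1}(\Phi_k)^2\le C_2\dz^\tz a_{i,k}(\Phi_k)^2\}
\in\cf_{k+1}.$$
Since $\nu_k\sim w_{t_k}$, we have $\pp(G_k\,|\,\cf_k)\gs\dz^n$. Hence, by Lemma
\ref{l3.3},
$$\ee\,\sigma_k^2\ls\ee(\sigma_k^2\chi_{G_k})\le\ee\|\tau_kL'\Phi_k\|_k^2
+\sum_{i=1}^D\ee\big(a_{i,k}(\Phi_k)^2\chi_{\ce_{i,k}}\big).$$
The first term is handled by Lemma \ref{l3.4}(iii).

Fix $i$. Let $S_1,S_2,\dots$ be the successive values of $k+1\in\{1,\dots,K\}$ for
which $\ce_{i,k}$ occurs, with $S_j\equiv\fz$ once these are exhausted. They are
stopping times. Put $A_j\equiv a_{i,S_j-1}(\Phi_{S_j-1})$ if $S_j<\fz$, and
$A_j\equiv0$ otherwise. We must show that $\sum_j\ee A_j^2\ls\|f\|_0^2$. This sum
is finite by Lemma \ref{l3.4}(i), because $K<\fz$.

On $G_k$, Lemma \ref{l2.1} gives $\|g\|_k\ls\|g\|_{k+1}$ for all $g\in\ch$. In
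particular, on $\{S_1<\fz\}$,
$$A_1\ls\|\Phi_{S_1-1}-\Phi_{S_1}\|_{S_1}+\|\Phi_{S_1}\|_{S_1}.$$
So $\ee A_1^2\ls\|f\|_0^2$ by Lemma \ref{l3.4}(i) and (ii).

Next let $S\equiv S_j$, $T\equiv S_{j+1}$ and $\Psi\equiv P_S\Phi_{S-1}$. On
$\{T<\fz\}$, we have $S\le T-1$, and $G_{T-1}$ occurs. Therefore
\begin{align*}
A_{j+1}&\le a_{i,T-1}(\Psi)+\|\Phi_{T-1}-\Psi\|_{T-1}\\
&\le\max_{S\le l\le K}a_{i,l}(\Psi)+C\big(\|\Phi_{T-1}-\Phi_T\|_T
+\|\Phi_T-\Phi_S\|_T+\|\Phi_S-\Psi\|_T\big).
\end{align*}
On $\{S<\fz\}$, Lemma \ref{l3.2} and the definition of $\ce_{i,S-1}$ give
$$\ee_S\max_{S\le l\le K}a_{i,l}(\Psi)^2\le C_1a_{i,S}(\Phi_{S-1})^2
\le C_1C_2\dz^\tz A_j^2\le\tfrac14A_j^2,$$
by \eqref{3.8}. On the same set, \eqref{3.4} and \eqref{3.6} give
$$\ee_S\|\Phi_S-\Psi\|_{T\wedge K}^2=\|\Phi_S-\Psi\|_S^2
\ls\|\Phi_S-\Phi_{S-1}\|_S^2+\|\tau_{S-1}L'\Phi_{S-1}\|_S^2.$$
Square the estimate for $A_{j+1}$, take expectations and sum over $j$. Since the
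finite $S_j$ are distinct, we arrive at
\begin{align*}
\sum_{j\ge1}\ee A_{j+1}^2\le\frac12\sum_{j\ge1}\ee A_j^2
&+C\sum_{j\ge1}\ee\|\Phi_{S_{j+1}\wedge K}-\Phi_{S_j\wedge K}\|_{S_{j+1}\wedge K}^2\\
&+C\sum_{k=0}^{K-1}\ee\big(\|\Phi_{k+1}-\Phi_k\|_{k+1}^2
+\|\tau_kL'\Phi_k\|_{k+1}^2\big).
\end{align*}
By Lemma \ref{l3.4} and \eqref{3.4}, the last two sums are $\ls\|f\|_0^2$.
Absorbing the first sum on the right completes the proof.
\end{proof}

\subsection{Extrapolation to $b=-1$}\label{s3.5}

\begin{lem}\label{l3.7}
For $0\le k\le K$,
$$\|Q_kf\|_k\ls\sigma_k+\sum_{b=1}^D\big(\|\tau_kLu_k^b\|_k+\|R_kh_k^b\|_k\big).$$
\end{lem}

\begin{proof}
We work in the Hilbert space $(\ch,\la\cdot,\cdot\ra_k)$ and omit the index $k$.
For $r\in\ch$, let $Er\in\cd$ be the solution of
$$\la Er,v\ra+\la\tau LEr,\tau Lv\ra=\la r,v\ra\qquad(v\in\cd).$$
Define $E'r\in\cd'$ in the same way with $L'$. Then $E$ and $E'$ are self-adjoint,
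with $0\le E,E'\le I$. By \eqref{3.9} and \eqref{3.10},
\begin{equation}\label{3.11}
u^b=Er^b,\qquad\phi^b=bE'r^b,\qquad h^b=(I-E')r^b,\qquad r^b=(I+E+bE')^{-1}f.
\end{equation}

{\it Step 1. There is a constant $c_0\in(0,1)$ such that $I+E-E'\ge c_0I$.}
We have $\la Er,r\ra=\|Er\|^2+\|\tau LEr\|^2$. Testing the equation for $Er$ with
$v=Rg$ therefore gives $\|R^\dagger r\|^2\ls\la Er,r\ra$. With $\phi\equiv E'r$, we
also have
\begin{gather*}
\la(I-E')r,r\ra=\|r-\phi\|^2+\|\tau L'\phi\|^2,\\
(I-R')r=(I-R')(r-\phi)+R'\tau L'\phi.
\end{gather*}
Hence $\|(I-R')r\|^2\ls\la(I-E')r,r\ra$. By \eqref{3.5},
$\|r\|\le\|R^\dagger r\|+\|(I-R')r\|+\frac12\|r\|$, and Step 1 follows.

{\it Step 2. Put $r^{-}\equiv(I+E-E')^{-1}f$. There are numbers $\gamma_b$ with}
\begin{equation}\label{3.12}
|\gamma_b|\ls1,\qquad\Big\|r^--\sum_{b=1}^D\gamma_br^b\Big\|\ls\sigma.
\end{equation}
Let $Z\equiv(I+E)^{-1}E'$ and $y\equiv(I+E)^{-1}f$. The operator $Z$ is
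self-adjoint for the equivalent inner product $\la(I+E)\cdot,\cdot\ra$. By Step 1,
its spectrum lies in $[0,\lambda]$, where $\lambda\equiv1-c_0/2$. Moreover,
$$r^b=(I+bZ)^{-1}y,\qquad r^-=(I-Z)^{-1}y,\qquad\phi^b=(I+E)bZ(I+bZ)^{-1}y.$$
Choose a unit vector $c\in\cc^D$ with $\|\Phi c\|=\sigma$, and write
$$\sum_{b=1}^D\frac{c_bbz}{1+bz}=\frac{zp(z)}{\pi(z)},\qquad
\pi(z)\equiv\prod_{b=1}^D(1+bz).$$
The map $c\mapsto p$ is a linear isomorphism onto the polynomials of degree less
than $D$. So the largest coefficient of $p$ has modulus $\sim1$.

Factor $p(z)=a\,p_0(z)\prod_j(1-z/\zeta_j)$, where $p_0$ is monic with all its
zeros in $|z|<(1+\lambda)/2$, and $|\zeta_j|\ge(1+\lambda)/2$. The coefficients of
$p/a$ are bounded, so $|a|\gs1$. Consequently $|p_0|\ls|p|$ on $[0,\lambda]$. Also
$|p_0(1)|\gs1$. Thus
$$\widetilde p(z)\equiv\frac1{1-z}\Big[\pi(z)-\frac{\pi(1)}{p_0(1)}\,zp_0(z)\Big]$$
is a polynomial of degree less than $D$ with bounded coefficients. Expand
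$\widetilde p/\pi=\sum_b\gamma_b(1+bz)^{-1}$. Then $|\gamma_b|\ls1$ and, on
$[0,\lambda]$,
$$\Big|\frac1{1-z}-\sum_{b=1}^D\frac{\gamma_b}{1+bz}\Big|
=\Big|\frac{\pi(1)\,zp_0(z)}{p_0(1)(1-z)\pi(z)}\Big|\ls\Big|\frac{zp(z)}{\pi(z)}\Big|.$$
The spectral theorem for $Z$ now gives \eqref{3.12}.

{\it Step 3.} Since $f=Er^-+(I-E')r^-$, \eqref{3.11} and \eqref{3.12} give
$$\Big\|f-\sum_{b=1}^D\gamma_b(u^b+h^b)\Big\|\ls\sigma.$$
Apply $Q$, and use $Qu^b=R^2\tau Lu^b$ and $Qh^b=(I-R)Rh^b$.
\end{proof}

We use the following theorem of McIntosh \cite{m}. If $L$ is sectorial of angle
$\nu$ in a Hilbert space, and both $L$ and $L^\ast$ satisfy \eqref{1.2}, then the
part of $L$ in the closure of its range has a {\it bounded $H_\fz$-calculus}. This
means that $\|\varphi(L)\|\le C_\gamma\sup|\varphi|$ for every
$\gamma\in(\nu,\pi)$ and every bounded holomorphic function $\varphi$ on the
interior of $S_\gamma$.

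\begin{thm}\label{t3.1}
Let $(\cx,d,\mu)$, $\Omega$ and $\ck$ be as in Subsection \ref{s2.1}. Let $L$ be a
sectorial operator in $L^2(\Omega;\ck)$ satisfying {\rm(L1)} and {\rm(L2)}. Then
$L$ and $L^\ast$ satisfy \eqref{1.2}, and $L$ has a bounded $H_\fz$-calculus on the
closure of its range. In particular, this holds if $\dim\ck<\fz$ and the kernels
of $e^{-tL}$ satisfy \eqref{2.1}.
\end{thm}

\begin{proof}
The function $Q_kf$ is not random. By \eqref{3.4} and Lemmas \ref{l3.4}--\ref{l3.7},
$$\sum_{k=0}^{K-1}\|Q_kf\|_0^2=\sum_{k=0}^{K-1}\ee\|Q_kf\|_k^2\ls\|f\|_0^2.$$
Since $W_0\sim w_{t_0}$, this means that
$$\sum_{k=0}^{K-1}\int|Q_kf|^2w_{t_0}(x_0,\cdot)\,d\mu
\ls\int|f|^2w_{t_0}(x_0,\cdot)\,d\mu.$$
Integration in $x_0$ gives $\sum_{k<K}\|Q_kf\|_{L^2}^2\ls\|f\|_{L^2}^2$, with a
constant independent of $t_0$ and $K$. Hence, with $\psi(z)\equiv z(1+z)^{-2}$,
$$\sum_{k\in\mathbb Z}\|\psi(\dz^{mk}tL)f\|_{L^2}^2\ls\|f\|_{L^2}^2\qquad(t>0).$$
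Integrating over $t\in[\dz^m,1]$ against $dt/t$ yields \eqref{1.2}. The same proof
applies to $L^\ast$, so McIntosh's theorem gives the calculus. The last assertion
follows from Lemma \ref{l2.2}.
\end{proof}

\section{Predual spaces of the spaces $B_{\oz,L}$}\label{s4}

\subsection{The duality theorems}\label{s4.1}

The theorem of Jiang and Yang \cite[Theorem 4.4]{jy} states that \eqref{1.1} holds
under (a), (b) and (c), in the sense of (i) and (ii) below. Here
$\la\cdot,\cdot\ra$ is the pairing between $\mathrm{BMO}_{\rho,L^\ast}(\rn)$ and
$B_{\oz,L}(\rn)$.

\begin{thm}\label{t4.1}
Assumption {\rm(a)} implies Assumption {\rm(b)}. Under {\rm(a)} and {\rm(c)} alone,
$(\mathrm{VMO}_{\rho,L^\ast}(\rn))^\ast=B_{\oz,L}(\rn)$ in the following sense.

{\rm(i)} Each $g\in B_{\oz,L}(\rn)$ defines a functional $f\mapsto\la f,g\ra$ on
$\mathrm{VMO}_{\rho,L^\ast}(\rn)$ of norm at most $C\|g\|_{B_{\oz,L}(\rn)}$.

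{\rm(ii)} Each $\ell\in(\mathrm{VMO}_{\rho,L^\ast}(\rn))^\ast$ is of this form, with
$\|g\|_{B_{\oz,L}(\rn)}\le C\|\ell\|$.
\end{thm}

\begin{proof}
The bound \eqref{2.6} implies \eqref{2.1} for any positive
$\tz<\min\{1,m,\tz(L)\}$. By Lemma \ref{l2.2}, $L$ is one-to-one and has dense
range. By Theorem \ref{t3.1}, it has a bounded $H_\fz$-calculus. Thus (b) holds,
and \cite[Theorem 4.4]{jy} applies.
\end{proof}

Now let $\cx$ be a doubling metric measure space. Let $L$ be one-to-one and
sectorial of angle less than $\pi/2$ in $L^2(\cx)$, and let it satisfy the
Davies-Gaffney estimate
\begin{equation}\label{4.1}
\|\chi_Fe^{-tL}\chi_E\|_{L^2\to L^2}\le Ce^{-c\,\mathrm{dist}(E,F)^2/t}
\end{equation}
for all closed sets $E,F$. Let $\oz$ be positive, continuous, strictly increasing
and concave, with critical lower type in $(0,1]$. Liang, Yang and Yuan
\cite[Theorem 4.2]{lyy} proved that, if $L$ also has a bounded $H_\fz$-calculus,
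then
\begin{equation}\label{4.2}
(\mathrm{VMO}_{\rho,L}(\cx))^\ast=B_{\oz,L^\ast}(\cx),
\end{equation}
with the spaces defined as in \cite{lyy}.

\begin{thm}\label{t4.2}
Let $\cx$, $L$ and $\oz$ be as just described, with no assumption on the functional
calculus. If $L$ satisfies {\rm(L1)} and {\rm(L2)}, then \eqref{4.2} holds. In
particular, if $\mu(\cx)=\fz$, then \eqref{4.2} holds for every bounded analytic
semigroup whose kernels satisfy
$|p_t(x,y)|\le CV(x,\sqrt t)^{-1}e^{-c\,d(x,y)^2/t}$.
\end{thm}

\begin{proof}
A one-to-one sectorial operator in a Hilbert space has dense range, so Theorem
\ref{t3.1} supplies the calculus required in \cite{lyy}. A Gaussian bound implies
\eqref{2.1} with $m=2$ and $\tz=1$, and it implies \eqref{4.1} by Schur's test.
Lemma \ref{l2.2} then gives the remaining hypotheses.
\end{proof}

\subsection{Two examples}\label{s4.2}

(i) {\it Multiplicative perturbations.} Let $-L_0$ generate a positivity preserving
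semigroup in $L^2(\Omega)$ satisfying \eqref{2.1}. Let $b\in L^\fz(\Omega)$ with
$\mathrm{Re}\,b\ge c>0$, and put $L\equiv bL_0$. Choose $\lambda>\ez>0$ with
$|\lambda-b^{-1}|\le\lambda-\ez$, and let $R\equiv(\lambda I+t^mL_0)^{-1}$. Then
$$(I+t^mL)^{-1}=\sum_{k\ge0}R[(\lambda-b^{-1})R]^kb^{-1}.$$
By positivity, the $k$-th term is dominated by $C(\lambda-\ez)^kR^{k+1}$, whose norm
is $\ls(1-\ez/\lambda)^k$. The sum is dominated by $C(\ez I+t^mL_0)^{-1}$. So $L$ is
sectorial, and (L1) follows from Lemma \ref{l2.2} applied to $L_0/\ez$. To verify
(L2), truncate the series and approximate each $R$ in norm by an operator with
kernel $\ls w_t$, as in the proof of Lemma \ref{l2.2}. Products of such operators
again have kernels $\ls w_t$, by Lemma \ref{l2.1}(iii).

Hence $bL_0$ has a bounded $H_\fz$-calculus on the closure of its range. For the
Laplacian on $\rn$, this recovers the $L^2$ result of McIntosh and Nahmod
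\cite{mn}. In general, it requires no regularity of $\Omega$ or of the kernels of
$e^{-tL_0}$.

(ii) {\it Assumption {\rm(L2)} cannot be omitted from Theorem \ref{t3.1}.} By
\cite{my}, there is a one-to-one operator $A$ in $\ck=\ell^2$ which is sectorial of
angle less than $\pi/2$ and has no bounded $H_\fz$-calculus. Let
$\Delta\equiv-\sum_j\partial_j^2$, and let $-L$ generate the bounded analytic
semigroup $e^{-t\Delta}\otimes e^{-tA}$ in $L^2(\rn;\ell^2)$. Its kernels have
Gaussian bounds in operator norm, so $L$ is one-to-one and satisfies (L1), by Lemma
\ref{l2.2}.

Let $\varphi$ be bounded and holomorphic on a larger sector, with power decay at $0$
and $\fz$. Then $\varphi(L)$ is the Fourier multiplier with symbol
$\varphi(|\xi|^2I+A)$. This symbol is norm continuous in $\xi$, so
$\|\varphi(A)\|\le\|\varphi(L)\|$. Thus $L$ has no bounded $H_\fz$-calculus.

\begin{rem}\label{r4.1}
The condition $q>2$ in (L1) was used only in Lemma \ref{l3.2}. We do not know
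whether Theorem \ref{t3.1} remains true for $q=2$.
\end{rem}

\end{document}
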